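\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\CM}{\mathcal M}
\newcommand{\CD}{\mathcal D}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\dprk}{\operatorname{dp-rk}}
\newcommand{\vc}{\operatorname{vc}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Walls, dp-rank and compact domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a group definable in an NIP structure. We show that the dimension of the compact group $G/G^{00}$ is at most the dp-rank of $G$, and that if the two are finite and equal then $G$ is compactly dominated. No amenability, distality or topology is assumed on $G$. The proofs rest on a construction of independent families of \emph{walls} in measure-preserving actions of compact groups.
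\end{abstract}

\section{Introduction}

Our main result is the following.

\begin{thm}\label{main}
Let $G$ be a group definable in a sufficiently saturated NIP structure, and let $\pi\colon G\to G/G^{00}$ be the quotient map.

\emph{(1)} If $\dprk G=n<\infty$ then $G/G^{00}$ is an inverse limit of compact Lie groups of dimension at most $n$. If $G$ is only strongly dependent, $G/G^{00}$ is still finite-dimensional.

\emph{(2)} If $\dim G/G^{00}=\dprk G<\infty$ then $G$ is compactly dominated: for every definable $X\sub G$, the set $\pi(X)\cap\pi(G\setminus X)$ has Haar measure zero.
\end{thm}

In o-minimal structures dp-rank is dimension. For a definably compact group in an o-minimal field, the equality in (2) is part of Pillay's conjecture, proved in \cite{HPP} using \cite{BOPP,EO}; so (1) is sharp. Compact domination for these groups was conjectured in \cite{HPP}. Otero and Peterzil \cite{OP} proved a consequence of it, that large sets contain torsion points, and the conjecture was then settled in \cite{HP,HPP2}. Theorem \ref{main} shows that the dimension equality, which we do not reprove, forces compact domination in every NIP structure. It applies, for example, to groups interpretable in weakly o-minimal structures and in real closed or algebraically closed valued fields, all of which have finite dp-rank. We return to torsion points in Corollary \ref{torsion}.

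The closest earlier work on (1) is by Hrushovski \cite{Hr}, who bounded the dimension of compact quotients in terms of VC-density, in the presence of an invariant measure. We also recall, without having the text at hand, a recent preprint of Stonestrom that dispenses with the measure and gives a bound quadratic in the VC-density. A bound on the VC-density of the formulas on $G$ is also a bound on dp-rank, so (1) gives the optimal bound of this kind for $G/G^{00}$, from a weaker hypothesis. As for (2), compact domination is known for fsg groups in distal theories \cite{Sd}, and a version restricted to generic types is known for definably amenable groups \cite{Sv,CS}. Here amenability is part of the conclusion.

We first show that a compact group action of dimension $n$ carries $n$ independent rows of thin walls, each wall built from boundedly many translates of one set. We then obtain such an action from limits of translations of $G$. This gives (1), and its analogue for Kim--Pillay strong types. For (2) we show that a failure of amenability, or of domination, supplies one more row.

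\section{Walls}

Throughout this section $C$ is a compact group acting continuously and transitively, on the right, on a compact space $Y$. Compact spaces are Hausdorff. If $K$ is a closed normal subgroup and $C/K$ is a Lie group, then $Y/K$ is a manifold. We let $\dim Y$ be the supremum of the dimensions of these manifolds. For $Y=C$ this is the usual dimension of a compact group. Normalized Haar measure is denoted by $|\cdot|$.

\begin{fact}\label{facts}
\emph{(i) \cite{HW}} For all $v$ and $\eps>0$ there is $k(v,\eps)$ such that, for every set system of VC-dimension at most $v$ on a nonempty finite set $I$, some $k(v,\eps)$-tuple from $I$ meets all members of size at least $\eps\cdot\#I$.

\emph{(ii) \cite[Lemma 4.19]{HM}} One-parameter subgroups lift along continuous surjective homomorphisms of compact groups.
\end{fact}

\begin{definition}
A \emph{system over $Y$} consists of a probability space $(\Omega,\mu)$, a measurable map $\lambda\colon\Omega\to Y$, a compact group $H$, a continuous surjective homomorphism $\rho\colon H\to C$, and an action $h\mapsto T_h$ of $H$ on $L^\infty(\mu)$ by $\mu$-preserving algebra automorphisms. We require that $h\mapsto T_hf$ be continuous in the $L^2$-norm for every $f$, and that
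$$T_h(\varphi\circ\lambda)=\varphi\big(\lambda(\cdot)\rho(h)\big)\qquad\text{for all continuous }\varphi\colon Y\to\mathbb R.$$
\end{definition}

Fix a system. Measurable sets are taken modulo null sets, and $T_hD$ is the set with indicator $T_h1_D$. For compact $V\sub H$ of positive measure put
$$P_Vf=\frac1{|V|}\int_VT_hf\,dh,\qquad P=P_H.$$
A family $\CD$ of measurable sets \emph{shatters} $h_1,\dots,h_r\in H$ if for every $J\sub\{1,\dots,r\}$ there is $D\in\CD$ such that $\bigcap_{j\in J}T_{h_j}D\setminus\bigcup_{j\notin J}T_{h_j}D$ has positive measure. Let $\vc(\CD)$ be the supremum of such $r$.

\begin{lem}\label{net}
Let $\CD$ be finite with $\vc(\CD)\le v$, let $V\sub H$ be compact of positive measure, and let $k=k(v,\eps)$. There is $(q_1,\dots,q_k)\in V^k$ such that
$$\{P_V1_D>\eps\}\sub T_{q_1}D\cup\dots\cup T_{q_k}D\qquad\text{for all }D\in\CD.$$
\end{lem}
\begin{proof}
For $a_1,\dots,a_r\in V$ put $f_{D,r}=\frac1r\sum_jT_{a_j}1_D$. If the $a_j$ are independent and uniform in $V$, the expectation of $\|f_{D,r}-P_V1_D\|_2^2$ is at most $1/r$. So we can choose these points, for each $r$, so that $f_{D,r}\to P_V1_D$ in $L^2$ for all $D\in\CD$.

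As $D$ ranges over $\CD$ and $x$ over a conull set, the sets $\{j:x\in T_{a_j}D\}$ form a set system of VC-dimension at most $v$. Fact \ref{facts}(i) gives $q\in V^k$ such that $\bigcup_lT_{q_l}D$ contains $\{f_{D,r}\ge\eps\}$ for every $D$. Letting $r\to\infty$, we see that the continuous function
$$q\mapsto\sum_{D\in\CD}\mu\Big(\{P_V1_D>\eps\}\setminus\bigcup_lT_{q_l}D\Big)$$
has infimum $0$ on the compact set $V^k$. Hence it vanishes somewhere.
\end{proof}

\begin{definition}
1) Let $(F_i^+,F_i^-)$, $i\le n$, be pairs of disjoint closed subsets of $Y$. A \emph{cube} for these pairs is a map
$$\tau\colon[-1,1]^n\to Y,\qquad\tau(t)=y_0\,\gamma_n(t_n)\cdots\gamma_1(t_1),$$
where the $\gamma_i$ are one-parameter subgroups of $C$, which sends the face $t_i=\pm1$ into $F_i^\pm$.

2) A set $D\sub\Omega$ \emph{separates} $(F^+,F^-)$ if there are open $U^\pm\supseteq F^\pm$ with $\lambda^{-1}(U^+)\sub D$ and $\lambda^{-1}(U^-)\cap D=\emptyset$.

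3) The \emph{wall} of $D$ at $b=(b_1,\dots,b_k)\in H^k$ is
$$W(D,b)=\bigcup_lT_{b_l}D\setminus\bigcap_lT_{b_l}D.$$
Given sets $D_1,\dots,D_n$ and tuples $b_{ij}$ ($i\le n$, $j\le N$), the \emph{cell} of $\eta\in\{1,\dots,N\}^n$ is
$$\bigcap_{i\le n}\Big(W(D_i,b_{i\eta(i)})\setminus\bigcup_{j\ne\eta(i)}W(D_i,b_{ij})\Big).$$
\end{definition}

\begin{lem}\label{cubes}
Let $\kappa\le\omega$ and $\dim Y\ge\kappa$. There is a sequence of $\kappa$ pairs $(F_i^+,F_i^-)$ of disjoint closed sets such that, for every finite $n\le\kappa$, the first $n$ pairs have a cube.
\end{lem}
\begin{proof}
Choose a finite or infinite chain $C=K_0\supseteq K_1\supseteq\cdots$ of closed normal subgroups with Lie quotients, such that the numbers $d_s=\dim Y/K_s$ increase strictly and have supremum at least $\kappa$. Fix $y_0\in Y$. Its $K_{s-1}$-orbit in $Y/K_s$ is a homogeneous manifold of dimension $d_s-d_{s-1}$. By the inverse function theorem and Fact \ref{facts}(ii), there are one-parameter subgroups $\gamma_i$ of $K_{s-1}$, for $d_{s-1}<i\le d_s$, such that
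$$y_0\,\gamma_{d_s}(t_{d_s})\cdots\gamma_{d_{s-1}+1}(t_{d_{s-1}+1})$$
is, modulo $K_s$, an injective function of the variables $t_i\in[-1,1]$.

By induction on $s$, the map $\tau_s(t)=y_0\gamma_{d_s}(t_{d_s})\cdots\gamma_1(t_1)$ is injective modulo $K_s$. Indeed, its value modulo $K_{s-1}$ determines $t_1,\dots,t_{d_{s-1}}$, and those factors can then be cancelled. Later factors lie in $K_s$ and do not change the value modulo $K_s$. So for $d_{s-1}<i\le d_s$ we may take $F_i^\pm=\tau_s(\{t_i=\pm1\})K_s$.
\end{proof}

The point of the next lemma is that the lengths $k_i$ do not depend on $N$.

\begin{lem}\label{walls}
Assume that the pairs $(F_i^+,F_i^-)$, $i\le n$, have a cube, that $D_i$ separates the $i$th pair, and that $\vc\{D_i,\Omega\setminus D_i\}\le v_i$. Put $k_i=k(v_i,1/4)$. Let $Z_1,\dots,Z_s$ be $H$-invariant sets of positive measure. Then for every $N$ there are $b_{ij}\in H^{k_i}$ \emph{(}$i\le n$, $j\le N$\emph{)} such that every cell meets every $Z_l$ in positive measure.
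\end{lem}
\begin{proof}
Choose continuous $\varphi_i^\pm\colon Y\to[0,1]$, equal to $1$ near $F_i^\pm$, with
$$\varphi_i^+\circ\lambda\le1_{D_i}\le1-\varphi_i^-\circ\lambda .$$
Fix a compact neighborhood $V_0$ of $1\in H$ such that $\varphi_i^\pm=1$ on $F_i^\pm\rho(V_0V_0)$. Fix $\delta>0$ with $snN^{n+1}\delta<|V_0|$.

Let $V\sub V_0$ be a compact neighborhood of $1$ and put $f_i=P_V1_{D_i}$. Lemma \ref{net}, applied to $D_i$ and its complement, gives $Q_i\in V^{k_i}$ with
$$B_i:=W(D_i,Q_i)\supseteq\{1/4<f_i<3/4\}.$$
We have
$$\int P1_{B_i}\,d\mu=\mu(B_i)\le k_i\sup_{h\in V}\mu(T_hD_i\sd D_i),$$
which tends to $0$ as $V$ shrinks. So we can fix $V$ such that the invariant set $\bigcap_i\{P1_{B_i}\le\delta\}$ meets each $Z_l$ in positive measure. Shrinking the $Z_l$, we may assume that $P1_{B_i}\le\delta$ on each of them.

\medskip\noindent{\bf Claim.} For all $l$ and all $a_1,\dots,a_n\in V_0$, the set $Z_l\cap\bigcap_iT_{a_i}B_i$ has positive measure.

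\medskip\noindent{\bf Proof.} Let $\mathcal A$ consist of those $f\in L^\infty(\mu)$ for which $h\mapsto T_hf$ is continuous in the $L^\infty$-norm. This is a closed $H$-invariant unital subalgebra, hence isomorphic to the algebra of continuous functions on its space of characters. It contains $1_{Z_l}$ and every $\varphi\circ\lambda$ with $\varphi$ continuous. It also contains $f_i$, because $\|T_hf_i-f_i\|_\infty\le|hV\sd V|/|V|$.

Take a character $\omega$ of $\mathcal A$ with $\omega(1_{Z_l})=1$. The map $\varphi\mapsto\omega(\varphi\circ\lambda)$ is evaluation at some $y\in Y$, and we say that $\omega$ lies over $y$. Then $\omega\circ T_h$ lies over $y\rho(h)$. As $\rho$ is onto and $C$ is transitive, we may assume that $\omega$ lies over the base point $y_0$ of the cube $\tau$. Lift the $\gamma_i$ to one-parameter subgroups $\tilde\gamma_i$ of $H$, and set
$$\omega_t=\omega\circ T_{\tilde\gamma_n(t_n)\cdots\tilde\gamma_1(t_1)}.$$
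Then $\omega_t$ lies over $\tau(t)$, and $\omega_t(1_{Z_l})=1$.

The function $t\mapsto\omega_t(T_{a_i}f_i)$ is continuous with values in $[0,1]$. We have $T_{a_i}f_i\ge\psi\circ\lambda$, where
$$\psi(y)=\frac1{|V|}\int_V\varphi_i^+\big(y\rho(a_ih)\big)\,dh$$
equals $1$ on $F_i^+$. So our function is $1$ on the face $t_i=1$. In the same way it is $0$ on the face $t_i=-1$. By the Poincar\'e--Miranda theorem there is $t$ at which all $n$ functions equal $1/2$. Thus $\omega_t$ does not vanish on
$$1_{Z_l}\prod_i\max\big(0,\tfrac14-|T_{a_i}f_i-\tfrac12|\big)\in\mathcal A.$$
This function is therefore nonzero in $L^\infty(\mu)$, and it vanishes outside the set in question. This proves the Claim.

\medskip
Now choose $a_{ij}\in V_0$ independently and uniformly, and put $b_{ij}=a_{ij}Q_i$, so that $W(D_i,b_{ij})=T_{a_{ij}}B_i$. Fix $\eta$ and $l$, and condition on the elements $a_{i\eta(i)}$. By the Claim,
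$$O=Z_l\cap\bigcap_iT_{a_{i\eta(i)}}B_i$$
has positive measure. For $j\ne\eta(i)$, the expectation of $\mu(O\cap T_{a_{ij}}B_i)$ is
$$\int_OP_{V_0}1_{B_i}\,d\mu\le\frac1{|V_0|}\int_OP1_{B_i}\,d\mu\le\frac{\delta}{|V_0|}\,\mu(O).$$
By Markov's inequality, these walls cover $O$ with probability at most $nN\delta/|V_0|$. There are $sN^n$ pairs $(\eta,l)$, so with positive probability this happens for none of them.
\end{proof}

\section{Limits of translations}

We keep $C$ and $Y$ as before. Let $\Gamma$ be an abstract group acting on the right, by homeomorphisms, on a nonempty compact totally disconnected space $S$. Let $\theta\colon\Gamma\to C$ be a homomorphism with dense image, and let $\lambda\colon S\to Y$ be continuous with $\lambda(xg)=\lambda(x)\theta(g)$. We assume:
\begin{quote}
For every clopen $D\sub S$, the sets $\{g\in\Gamma:xg\in D\}$, for $x\in S$, form a family of finite VC-dimension.
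\end{quote}

Write $R_gf(x)=f(xg)$ and $R_gD=\{x:xg\in D\}$. Walls and cells of tuples from $\Gamma$ are defined with $R$ in place of $T$. A \emph{measure} on $S$ is a Radon probability measure. The group acts on measures by $(\nu g)(f)=\nu(R_gf)$. For an ultrafilter $a\in\beta\Gamma$ put $\nu a=\lim_{g\to a}\nu g$ and $\theta(a)=\lim_{g\to a}\theta(g)$. Let
$$\Sigma(\nu)=\{a\in\beta\Gamma:\nu a=\nu\}.$$

For clopen $D$, the dual family $\{R_gD:g\in\Gamma\}$ also has finite VC-dimension, so it is totally bounded in $L^2(\mu)$ for every measure $\mu$ \cite{Du}. By uniform approximation, the same holds for $\{R_gf:g\in\Gamma\}$ whenever $f$ is continuous. Hence the limit
$$T_af=\lim_{g\to a}R_gf$$
exists in the $L^2(\mu)$-norm and depends continuously on $a\in\beta\Gamma$.

\begin{lem}\label{group}
Let $\mu$ be the average of measures $\nu_1,\dots,\nu_s$, and let $\Sigma=\bigcap_l\Sigma(\nu_l)$. For $a\in\Sigma$, the map $T_a$ extends to an automorphism of $L^\infty(\mu)$ preserving every $\nu_l$, and
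$$H=\{(T_a,\theta(a)):a\in\Sigma\}$$
is a compact group. If $\theta(\Sigma)=C$, then $(S,\mu)$, $\lambda$, $H$ and the second projection $\rho$ form a system over $Y$.
\end{lem}
\begin{proof}
On continuous functions $T_a$ is unital, positive and multiplicative, since it is a bounded $L^2$-limit of such maps. As $\nu_l\le s\mu$, we have $\nu_l(T_af)=(\nu_la)(f)$. So for $a\in\Sigma$ we get $\|T_af\|_2^2=\mu(T_a(f^2))=\|f\|_2^2$. Thus $T_a$ extends to an isometry of $L^2(\mu)$, which is multiplicative on $L^\infty(\mu)$ and preserves each $\nu_l$.

Give the isometries the topology of pointwise convergence, in which composition is jointly continuous. Then $H$ is a continuous image of the compact set $\Sigma$, and it contains the identity. For $a,b\in\Sigma$ let $c=\lim_{h\to b}\lim_{g\to a}gh$. For continuous $f$,
$$T_cf=\lim_{h\to b}T_a(R_hf)=T_aT_bf.$$
It follows that $c\in\Sigma$, and clearly $\theta(c)=\theta(a)\theta(b)$. So $H$ is a compact topological monoid. Its only idempotent is the identity, because isometries are injective. The closure of the positive powers of any element contains an idempotent, so $H$ is a group.

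Finally, for continuous $\varphi$, the functions $R_g(\varphi\circ\lambda)$ converge uniformly to $\varphi(\lambda(\cdot)\theta(a))$ as $g\to a$.
\end{proof}

We will use the following immediate consequence of the definition of $T_a$.
\begin{quote}
$(*)$ Suppose that finitely many Boolean combinations of sets $T_hD$, with $h\in H$ and $D$ clopen, have positive measure. Then each $h$ that occurs can be replaced by some $g\in\Gamma$ so that the same combinations of the sets $R_gD$ are nonempty.
\end{quote}
In particular, for a family $\CD$ of clopen sets, $\vc(\CD)$ is at most the VC-dimension of the family of all $\{g:xg\in D\}$ with $x\in S$ and $D\in\CD$.

The next lemma replaces amenability. Its proof is the classical argument that irreducible affine flows are proximal \cite{Gp}. Related compact groups appear in the structure theory of tame flows and of Ellis groups \cite{Gt,CGK}, which we do not need.

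\begin{lem}\label{measure}
There is a measure $m$ on $S$ with $\theta(\Sigma(m))=C$.
\end{lem}
\begin{proof}
Let $\Pi$ be a minimal nonempty compact convex $\Gamma$-invariant set of measures, and let $m$ be an extreme point of $\Pi$. By Lemma \ref{group}, $\theta(\Sigma(m))$ is a closed subgroup of $C$.

Given $g\in\Gamma$, put $\nu=(m+mg)/2$. The closed convex hull of $\nu\Gamma$ is $\Pi$, by minimality. By Milman's theorem the extreme point $m$ lies in the closure of $\nu\Gamma$, so $m=\nu a$ for some $a\in\beta\Gamma$. Extremality now gives $ma=m$ and $m(ga)=m$. Hence $\theta(\Sigma(m))$ contains $\theta(a)$ and $\theta(g)\theta(a)$, and so contains $\theta(g)$. Since $\theta(\Gamma)$ is dense, we are done.
\end{proof}

\begin{thm}\label{flow}
Let $\kappa\le\omega$ and $\dim Y\ge\kappa$. There are a sequence of $\kappa$ clopen sets $D_i\sub S$ and integers $k_i$ with the following property. For every finite $n\le\kappa$ and every $N$ there are $b_{ij}\in\Gamma^{k_i}$ \emph{(}$i\le n$, $j\le N$\emph{)} all of whose cells are nonempty.
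\end{thm}
\begin{proof}
Take the pairs $(F_i^+,F_i^-)$ of Lemma \ref{cubes}. Each pair has neighborhoods with disjoint closures, and the preimages of these closures in $S$ are separated by a clopen set $D_i$. Lemmas \ref{measure} and \ref{group} give a system over $Y$. In it $\vc\{D_i,S\setminus D_i\}$ is bounded by a finite number $v_i$ depending only on $D_i$. Apply Lemma \ref{walls} with $s=1$ and $Z_1=S$, and then $(*)$.
\end{proof}

\section{The main result: the inequality}

From now on $\CM$ is a sufficiently saturated and homogeneous NIP structure, and definable means definable with parameters. Our general reference is \cite{Sb}.

A set $X$, type-definable over a small set $A$, has dp-rank at least $\kappa$ if there are $x\in X$ and $\kappa$ sequences, mutually indiscernible over $A$, none of which is indiscernible over $Ax$. This does not depend on the choice of $A$. The set is \emph{strongly dependent} if this fails for $\kappa=\omega$.

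\begin{lem}\label{criterion}
Let $\kappa\le\omega$ and $r\ge2$, and let $\Delta_1,\Delta_2,\dots$ be a sequence of $\kappa$ finite sets of formulas. Suppose that for every finite $n\le\kappa$ and every $N$ there are tuples $b_{ij}$ \emph{(}$i\le n$, $j\le N$\emph{)} with the following property. For all $r$-element sets $J_1,\dots,J_n\sub\{1,\dots,N\}$ there is $x\in X$ such that, for each $i$, the truth value at $(x,b_{ij})$ of some formula of $\Delta_i$ is not constant as $j$ ranges over $J_i$.

Then $\dprk X\ge\kappa$.
\end{lem}
\begin{proof}
Enlarge $A$ to contain the parameters of the $\Delta_i$. The property is type-definable and passes to subarrays. By Ramsey's theorem and compactness, it holds for some array of $\kappa$ mutually $A$-indiscernible infinite rows. By compactness again, a single $x\in X$ witnesses it for the first $r$ terms of every row. No row is indiscernible over $Ax$.
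\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $S=S_G(\CM)$ be the space of complete types over $\CM$ concentrating on $G$, and let $\Gamma=G$ act by right translation. Take $C=Y=G/G^{00}$ and $\theta=\pi$, and let $\lambda$ be the continuous extension of $\pi$ to $S$. Clopen subsets of $S$ are definable subsets of $G$, so the assumption of Section 3 holds by NIP.

Suppose that $\dim C\ge\kappa$, with $\kappa\le\omega$, and take $D_i$ and $k_i$ from Theorem \ref{flow}. Let $\Delta_i$ consist of the formula
\begin{equation}\label{formula}
\bigvee_{l\le k_i}xy_l\in D_i\ \wedge\ \bigvee_{l\le k_i}xy_l\notin D_i ,
\end{equation}
which defines the wall of $D_i$ at $y$. Given two-element sets $J_i$, choose $\eta$ with $\eta(i)\in J_i$ and take $x\in G$ in the cell of $\eta$. Then (\ref{formula}) holds at one index of $J_i$ and fails at the other. By Lemma \ref{criterion}, $\dprk G\ge\kappa$.

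Both assertions follow, since a compact group is the inverse limit of its Lie quotients.
\end{proof}

The same argument bounds spaces of strong types. Let $p$ be a complete type in finitely many variables over a small set $A$, and let $Y_p$ be the space of Kim--Pillay strong types over $A$ extending $p$. The compact group $\operatorname{Gal}_{KP}(A)$ acts continuously and transitively on $Y_p$ (see \cite{LP}).

\begin{thm}
If $p$ has finite dp-rank then $\dim Y_p\le\dprk p$. If $p$ is strongly dependent then $\dim Y_p$ is finite.
\end{thm}
\begin{proof}
Let $S$ be the space of complete types over $\CM$ extending $p$. Let $\Gamma=\operatorname{Aut}(\CM/A)$ and $C=\operatorname{Gal}_{KP}(A)$, acting on the right through inverses, and use the natural maps $\Gamma\to C$ and $S\to Y_p$. The translates of a clopen set $\phi(x,b)$ are instances of $\phi$. So the assumption of Section 3 holds, and the walls in each row of Theorem \ref{flow} are instances of one formula. Apply Lemma \ref{criterion} as before.
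\end{proof}

\section{The main result: the case of equality}

In this section $C=G/G^{00}$, and we assume that
$$\dim C=\dprk G=n<\infty.$$
We keep $S$, $\Gamma$ and $\lambda$ as in the proof of Theorem \ref{main}(1). Fix $n$ pairs $(F_i^+,F_i^-)$ in $C$ that have a cube, and definable sets $D_i$ separating them. Recall that the image under $\pi$ of a definable set is closed.

\begin{lem}\label{amenable}
$G$ is definably amenable.
\end{lem}
\begin{proof}
Take $m$ as in Lemma \ref{measure}. For $g\in G$ let $gm$ be its \emph{left} translate. Left and right translations commute, so $\Sigma(gm)=\Sigma(m)$. For definable $E\sub G$, consider the function $\phi_E(g)=(gm)(E)=m(g^{-1}E)$ on $G$. Its left translates are the functions $\phi_{gE}$.

Suppose that for every $E$ these translates form a totally bounded set in the supremum norm. Then every $\phi_E$ is almost periodic. Applying von Neumann's invariant mean to $\phi_E$ defines a left-invariant finitely additive probability measure on the definable sets, as required.

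Otherwise, there are $E$, $\eps>0$ and $g_1,g_2,\ldots\in G$ such that, for all $j<j'$, the set
$$E_{jj'}=g_jE\sd g_{j'}E$$
has measure greater than $\eps$ for some left translate $\nu_{jj'}$ of $m$. We show that then $\dprk G\ge n+1$. By NIP, the family of all sets $x^{-1}(gE\sd g'E)$, for $x,g,g'\in G$, has finite VC-dimension $v$. Let $k=k(v,\eps)$.

Fix $N\ge2$. Lemma \ref{group}, applied to the measures $\nu_{jj'}$ with $j<j'\le N$, gives a system over $C$ in which $H$ preserves each $\nu_{jj'}$. Hence $\nu_{jj'}(P1_{E_{jj'}})>\eps$, and the invariant set
$$Z_{jj'}=\{P1_{E_{jj'}}>\eps\}$$
has positive measure. By Lemma \ref{net} there is a single tuple $q\in H^k$ such that $Z_{jj'}\sub\bigcup_lT_{q_l}E_{jj'}$ for all $j<j'\le N$. By Lemma \ref{walls} there are walls of $D_1,\dots,D_n$, with lengths independent of $N$, all of whose cells meet every $Z_{jj'}$ in positive measure.

Now use $(*)$ to replace the parameters of the walls, and $q$, by elements of $G$. For every $\eta$ and all $j<j'\le N$, the cell of $\eta$ then contains some $x\in G$ such that
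$$xq_l\in g_jE\sd g_{j'}E\qquad\text{for some }l\le k.$$
So Lemma \ref{criterion} applies with $r=2$. The first $n$ rows use the formulas (\ref{formula}). Row $n+1$ uses the formulas $xy_l\in zE$ for $l\le k$, with parameters $(y,z)=(q,g_j)$. This contradicts $\dprk G=n$.
\end{proof}

We can now use the theory of definably amenable groups. Call a definable set $E\sub G$ \emph{negligible} if, for some $r$, there are $g_1,g_2,\ldots\in G$ such that any $r$ of the sets $g_jE$ have empty intersection. In \cite{CS} one says that $E$ $G$-divides; these are the sets that are not f-generic. Right translates of negligible sets are clearly negligible.

\begin{fact}[{\cite[Theorem 1.2 and Section 3]{CS}}]\label{cs}
Let $G$ be a definably amenable NIP group.

\emph{(i)} The negligible sets form a proper ideal. A type in $S$ contains no negligible set if and only if it is fixed by $G^{00}$ under left translation.

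\emph{(ii)} If $q$ is such a type and $D$ is definable, then
$$D^q=\{g\in G:D\in gq\}$$
is a union of cosets of $G^{00}$, and $\pi(D^q)$ is constructible, that is, a finite Boolean combination of closed sets.
\end{fact}

We also use Shelah's theorem \cite{Sh} that the expansion $\CM^{Sh}$ of $\CM$ by all externally definable sets is NIP.

\begin{lem}\label{null}
If $E$ is negligible then $|\pi(E)|=0$.
\end{lem}
\begin{proof}
Fix a $G^{00}$-invariant type $q\in S$. After a left translation we may assume that $\lambda(q)=1$. Consider the system in which $\Omega=H=C$, the measure is Haar measure, $\lambda$ and $\rho$ are the identity, and $T_cf(y)=f(yc)$. The sets $\pi(D_i^q)$ are Borel and separate the pairs $(F_i^+,F_i^-)$. Each $D_i^q$ is externally definable, so its translates have finite VC-dimension. Thus Lemma \ref{walls} applies to the sets $\pi(D_i^q)$.

Let
$$K=\{u\in G:ugD_i^q=gD_i^q\text{ for all }g\in G\text{ and }i\le n\}.$$
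This is a normal subgroup of $G$. It contains $G^{00}$ and is definable in $\CM^{Sh}$.

We note that $\pi(K)$ is closed. For a constructible set $B$, put $B_0=B$ and $B_{j+1}=\overline{B_j}\setminus B_j$. These sets are eventually empty, so $B$ is determined by the closed sets $\overline{B_j}$. The stabilizer of $B$ is then the intersection of their stabilizers, and so is closed.

Suppose that $|\pi(E)|>0$. The set $\pi(KE)=\pi(K)\pi(E)$ is closed and of positive measure. Its translates have finite VC-dimension, since $KE$ is definable in $\CM^{Sh}$. By Lemma \ref{net}, with $V=C$, finitely many right translates of it cover a conull subset of $C$. Being closed, they cover $C$. So $KE'=G$ for some finite union $E'$ of right translates of $E$.

The set $E'$ is negligible. Choose $r\ge2$ and $g_1,g_2,\dots$ such that any $r$ of the sets $g_jE'$ have empty intersection. Since $K$ is normal, each $g_jE'$ meets every coset of $K$.

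Fix $N$. Take walls of the sets $\pi(D_i^q)$ as in Lemma \ref{walls}, and lift their parameters to $G$. The preimages in $G$ of the cells are Boolean combinations of right translates of the $D_i^q$. They are therefore nonempty unions of cosets of $K$. For every $\eta$ and every $j\le N$, choose $x_{\eta j}\in g_jE'$ in the preimage of the cell of $\eta$.

Only finitely many points $x=x_{\eta j}$ and lifted parameters $g$ are involved. So there is $c\in G$ such that, for all of them and all $i$,
$$xg\in D_i^q\iff xgc\in D_i.$$
Replace each parameter $g$ by $gc$. We obtain definable walls (\ref{formula}), of lengths independent of $N$, such that $x_{\eta j}$ lies in the cell of $\eta$.

Add an $(n+1)$st row with the formula $x\in zE'$ and parameters $g_j$. Given $r$-element sets $J_1,\dots,J_{n+1}$, choose $\eta(i)\in J_i$ and $j\in J_{n+1}$. The point $x_{\eta j}$ lies in some but not all of the $r$ chosen sets in each row. By Lemma \ref{criterion}, $\dprk G\ge n+1$, a contradiction.
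\end{proof}

The last lemma does not use the assumption on dimension. The random subproducts in its proof are a device from \cite{BLS}.

\begin{lem}\label{shift}
Let $X\sub G$ be definable, and put $B=\pi(X)\cap\pi(G\setminus X)$. There is $u\in G^{00}$ with $|\pi(X\sd uX)|\ge|B|/2$.
\end{lem}
\begin{proof}
Assume that $|B|>0$. By outer regularity, it suffices to find $u\in G^{00}$ such that $\pi(X\sd uX)\not\sub U$ for every open $U\sub C$ with $|U|<|B|/2$. These are boundedly many type-definable conditions on $u$. By saturation, we need only treat finitely many such sets $U_1,\dots,U_s$.

By the law of large numbers there are $y_1,\dots,y_r\in B$ such that each $U_l$ contains $y_i$ for fewer than $r/2$ indices $i$. Let $A_i$ be the stabilizer of $X\cap\pi^{-1}(y_i)$ in $G^{00}$. It is a proper subgroup, because $G^{00}$ acts transitively on the fiber and $X$ meets the fiber without containing it. Choose $u_i\in G^{00}\setminus A_i$, and let
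$$u=u_1^{e_1}\cdots u_r^{e_r},$$
where the exponents are independent and uniform in $\{0,1\}$.

Fix $i$, and let $j$ be the last index with $u_j\notin A_i$. If all exponents but $e_j$ are fixed, at most one value of $e_j$ puts $u$ in $A_i$. So $u\notin A_i$ with probability at least $1/2$. Hence some choice of $u$ lies outside $A_i$ for at least $r/2$ indices $i$. For these indices $y_i\in\pi(X\sd uX)$, so no $U_l$ contains $\pi(X\sd uX)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $X\sub G$ be definable, and take $u$ as in Lemma \ref{shift}. The set $X\sd uX$ belongs to no $G^{00}$-invariant type. By Lemma \ref{amenable} and Fact \ref{cs}(i), it is negligible. By Lemma \ref{null}, its image in $C$ is null. Hence so is $\pi(X)\cap\pi(G\setminus X)$.
\end{proof}

We conclude with the question that motivated \cite{OP}. A definable set is \emph{generic} if finitely many of its translates cover $G$.

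\begin{cor}\label{torsion}
Assume that $G/G^{00}$ is a Lie group whose dimension equals $\dprk G$. If $G$ is abelian, or if $G^{00}$ is uniquely divisible, then every generic subset of $G$ contains a torsion point.
\end{cor}
\begin{proof}
If $X$ is generic then $|\pi(X)|>0$. By Theorem \ref{main}(2), the open set $C\setminus\pi(G\setminus X)$ is nonempty. Torsion is dense in a compact Lie group, so $X$ contains a coset $gG^{00}$ with $g^r\in G^{00}$ for some $r\ge1$. It suffices to find $u\in G^{00}$ that commutes with $g$ and satisfies $u^r=g^r$. Then $gu^{-1}$ is a torsion point of $X$.

If $G^{00}$ is uniquely divisible, let $u$ be the $r$th root of $g^r$ in $G^{00}$. It commutes with $g$ by uniqueness.

If $G$ is abelian, the definable subgroup $G^r$ of $r$th powers has image of finite index in $C$. By domination it contains a coset of $G^{00}$, and so has bounded index in $G$. Therefore $(G^{00})^r$ is a type-definable subgroup of bounded index in $G$. It must equal $G^{00}$, which gives $u$.
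\end{proof}

The Lie assumption cannot be dropped. A nonprincipal ultraproduct of the cyclically ordered groups $\mathbb Z/p\mathbb Z$, for $p$ prime, has dp-rank one and maps onto the circle. Theorem \ref{main} therefore applies to it, yet it is torsion-free.

\end{document}
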